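# Symplectic reflection algebras and all crepant models of Calogero–Moser spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gordon and Smith proved that a symplectic reflection algebra of a wreath product, at $t=0$, is derived equivalent to one crepant resolution of the spectrum of its centre. We treat every finite symplectic group, every parameter, and every projective crepant partial resolution. We show that each such partial resolution is a moduli space of semistable modules, and we give a derived equivalence with an explicit kernel. The symplectic analogue of the Craw–Ishii conjecture follows in all dimensions, as does the derived McKay correspondence for global symplectic quotients.

## 1. Introduction

Let $(V,\omega)$ be a complex symplectic vector space of dimension $2n$, and let $G\subset \mathrm{Sp}(V)$ be finite. Put $\mathcal S=\{s\in G:\operatorname{rk}(1-s)=2\}$, and let $\mathfrak c$ be the space of conjugation-invariant functions $\mathcal S\to\mathbb C$. Let $\omega_s$ be the form that equals $\omega$ on $(1-s)V$ and has kernel $V^s$. For $c\in\mathfrak c$ put
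$$H_c=(TV\rtimes G)\Big/\Big([x,y]-\sum_{s\in\mathcal S}c(s)\,\omega_s(x,y)\,s\Big).$$
Let $Z_c$ be its centre, $X_c=\operatorname{Spec}Z_c$, and $e=|G|^{-1}\sum_g g$. Thus $X_0\cong V/G$.

A *crepant model* of a normal Gorenstein variety $X$ is a projective birational morphism $\pi:Y\to X$ with $Y$ normal and $K_Y=\pi^*K_X$. We do not consider non-projective models.

### Previous results

* Gordon and Smith [GS] treat $G=S_n\ltimes\Gamma^n$. They construct one crepant resolution $Y_c\to X_c$ with $D^b(Y_c)\simeq D^b(H_c)$, using Haiman's $n!$ theorem [Ha].
* Bezrukavnikov and Kaledin [BK] prove $D^b(Y)\simeq D^b(H_0)$ for every $G$ and every projective crepant resolution of $V/G$, by quantization in characteristic $p$. Their introduction also indicates a moduli interpretation of $Y$.
* Losev classifies and deforms the resulting Procesi bundles for wreath products [Lo1]. For every $G$, he constructs Procesi sheaves on $\mathbb Q$-factorial terminalizations of $V/G$ and proves derived localization at $t=1$ [Lo2].
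* Every projective crepant resolution of $\mathbb C^3/G$, with $G\subset\mathrm{SL}_3$, is a moduli space of $G$-constellations. This is the Craw–Ishii conjecture [CI], proved by Yamagishi [Ya]. For wreath products, Bellamy and Craw [BC] realize all projective crepant resolutions of $V/G$ as quiver varieties.
* For global symplectic quotients, the derived McKay correspondence is known when the equivariant Hilbert scheme gives the crepant resolution [BKR, CT]. Two symplectic resolutions of the same variety are derived equivalent locally on the base [Ka2].

### Results

For $\theta\in\mathfrak c$ and a finite-dimensional $G$-module $N$, put
$$\langle\theta,N\rangle=\sum_{s\in\mathcal S}\theta(s)\operatorname{tr}(s,N).$$
Let $\mathfrak c_{\mathbb Q}\subset\mathfrak c_{\mathbb R}$ be the sets where all these numbers are rational, respectively real. They are rational and real forms of $\mathfrak c$, because $\mathcal S$ is stable under powers prime to $|G|$.

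Let $R=\mathbb CG$, so that $\langle\theta,R\rangle=0$. For $\theta\in\mathfrak c_{\mathbb R}$, an $H_c$-module structure on the $G$-module $R$ is *$\theta$-semistable* if $\langle\theta,N\rangle\le0$ for every submodule $N$. It is *stable* if the inequality is strict for $N\ne0,R$. Let $Y_{\theta,c}$ be the reduced closure of the stable locus in King's moduli space of semistable modules.

**Theorem A.** *Let $G$ and $c$ be arbitrary, and let $\pi:Y\to X_c$ be any crepant model. Put*
$$\mathcal P=(\pi^*(H_ce))^{\vee\vee},\qquad \mathcal A=\mathcal End_Y(\mathcal P).$$

1. *The sheaves $\mathcal P$ and $\mathcal A$ are maximal Cohen–Macaulay, $\mathbf R\Gamma(Y,\mathcal A)=H_c$, and*
$$\mathbf R\Gamma:D^b(\operatorname{coh}\mathcal A)\longrightarrow D^b(\operatorname{mod}H_c)$$
*is an equivalence.*
2. *There are $c'\in\mathfrak c$ and a homeomorphism $h:Y\to X_{c'}$, in the classical topology, such that $(Y,\mathcal A)$ at each point $y$ is étale locally isomorphic to $(X_{c'},H_{c'})$ at $h(y)$.*
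3. *We have $Y\cong Y_{\theta,c}$ over $X_c$ for some $\theta\in\mathfrak c_{\mathbb Q}$. Conversely, every $Y_{\theta,c}$ is a crepant model, and it is $\mathbb Q$-factorial and terminal for generic $\theta$.*
4. *If $Y$ is smooth, then for this $\theta$ every semistable module is stable, and $Y$ is the entire fine moduli scheme, with universal bundle $\mathcal P$. The functor*
$$\mathbf R\Gamma(\mathcal P\otimes-):D^b(\operatorname{coh}Y)\longrightarrow D^b(\operatorname{mod}H_c)$$
*is an equivalence.*

At $c=0$, part 4 is the Craw–Ishii statement for all finite symplectic groups. Since semistability equals stability, $\theta$ can be perturbed to be generic among all King parameters.

The formula for $\mathcal P$ involves no choices, so the equivalence globalizes.

**Theorem B.** *Let a finite group $\Gamma$ act faithfully and symplectically on a smooth connected quasi-projective symplectic variety $M$. Let $p:M\to M/\Gamma$ be the quotient map and $\pi:Y\to M/\Gamma$ any crepant model. Put $\mathcal P=(\pi^*p_*\mathcal O_M)^{\vee\vee}$. Then $\mathbf R\pi_*$ induces an equivalence*
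$$D^b(\operatorname{coh}\mathcal End\,\mathcal P)\simeq D^b(\operatorname{coh}^\Gamma M).$$
*If $Y$ is smooth, then $\mathcal P$ is locally free and $D^b(\operatorname{coh}Y)\simeq D^b(\operatorname{coh}^\Gamma M)$. In particular, all projective crepant resolutions of $M/\Gamma$ are derived equivalent.*

### What is new

For $\mathbb Q$-factorial terminalizations of $X_c$, one would expect some equivalence to follow by deforming the sheaves of [BK, Lo2]. To my knowledge, the following go beyond the literature: the explicit kernel on every crepant model, parts 2 and 3 and the moduli assertion of part 4 for arbitrary $G$, and Theorem B. The proofs use neither the $n!$ theorem nor characteristic $p$.

The main tool is quaternionic rotation of modules. For $n=1$ this is Kronheimer's construction [Kr]. For $G(\ell,1,n)$, Gordon [Go] compared Calogero–Moser spaces with resolutions by rotating quiver varieties. Griffeth [Gr] recently rotated simple modules of the Cherednik algebra of $S_n$ to reprove the $n!$ theorem. Proposition 4.1 extends his rotation theorem to all $G$, $c$ and $\theta$.

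Section 4 is modelled on Verbitsky's theory of hyperholomorphic bundles [Ve]. Section 5 adapts the method of [BKR], and the wall-crossing in Section 6 is in the spirit of [CI, BC].

## 2. Standard facts

We abbreviate "maximal Cohen–Macaulay" to MCM. Some sources below assume that $V$ is symplectically irreducible, but the proofs of the quoted statements do not use this.

**(F1)** We have $\operatorname{gr}H_c=SV\rtimes G$, $\operatorname{gr}Z_c=(SV)^G$, and $Z_c\cong eH_ce$. The ring $Z_c$ is a normal Gorenstein domain, and $H_c=\operatorname{End}_{Z_c}(H_ce)$ [EG, Theorems 1.3, 1.5, 3.1, 3.3]. Both $H_c$ and $H_ce$ are finite MCM $Z_c$-modules, since their associated graded modules are.

**(F2)** The Azumaya locus of $H_c$ is $X_c^{\rm reg}$. The simple modules over this locus are isomorphic to $R$ as $G$-modules, and all other simple modules have smaller dimension [EG, BG; see GS, §2.6]. Over a singular point some simple module is killed by $e$, since otherwise $H_c$ would be Morita equivalent to $Z_c$ near that point.

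**(F3)** The variety $X_c$ has rational, hence canonical, singularities, by Elkik's theorem [El] applied to its degeneration to $V/G$. Its smooth locus is symplectic [BG, Theorem 7.8], and the form extends to every resolution [Na].

**(F4)** Every exceptional divisor $E$ of discrepancy zero over $X_c$ has centre of codimension two. Indeed, on a resolution the extended form is nondegenerate at a general point of $E$, so its restriction to $E$ has rank $2n-2$. This restriction is generically pulled back from the centre [Ka1, Lemma 2.9]. The same holds for varieties étale over $X_c$.

## 3. The moduli spaces

### 3.1. Linear algebra

Since $G$ lies in a compact symplectic group, there is a $G$-equivariant antilinear map $j:V\to V$ such that $j^2=-1$, $\omega(jx,jy)=\overline{\omega(x,y)}$, and $\omega(x,jy)$ is a positive definite Hermitian form. Let $v_1,\dots,v_{2n}$ be an orthonormal basis. Then $jv_1,\dots,jv_{2n}$ is another. Give $R$ its standard Hermitian metric.

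Consider the graded algebra
$$C=\Big(\bigwedge V^*\otimes\operatorname{End}R\Big)^G .$$
Brackets denote supercommutators. The trace $\operatorname{tr}:C\to\bigwedge V^*$ kills them. An element $B\in C^1$ is the same as a $TV\rtimes G$-module structure $R_B$ on $R$, and $B^2(x,y)=[B(x),B(y)]$.

For $a\in\mathfrak c$ put
$$\kappa_a=\sum_s a(s)\,\omega_s\otimes s,\qquad z_a=\sum_s a(s)s,\qquad a^\dagger(s)=\overline{a(s^{-1})}.$$
The fixed set of $\dagger$ is $\mathfrak c_{\mathbb R}$. The $H_c$-module structures on $R$ form the closed set
$$\mathcal R_c=\{B\in C^1:B^2=\kappa_c\},$$
which we give the reduced structure.

**Lemma 3.1.** *Each $\kappa_a$ is central in $C$, and $\operatorname{tr}(\kappa_a\kappa_b)=0$.*

*Proof.* The form $\omega_s$ spans the top exterior power of the annihilator of $V^s$, and $s$ acts trivially on $V^*$ modulo that annihilator. Hence $\omega_s\wedge s\phi=\omega_s\wedge\phi$ for every form $\phi$. Write $\alpha\in C$ as $\sum\phi_i\otimes A_i=\sum s\phi_i\otimes sA_is^{-1}$. Then
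$$\alpha(\omega_s\otimes s)=\sum(\omega_s\wedge s\phi_i)\otimes sA_i=(\omega_s\otimes s)\alpha .$$
For the second claim, $\operatorname{tr}(ss',R)=0$ unless $s'=s^{-1}$, and $\omega_s\wedge\omega_{s^{-1}}=0$. ∎

Write $\iota$ for contraction, and put $\Lambda=\frac12\sum_a\iota(jv_a)\iota(v_a)$. On 2-forms, $\Lambda F=\frac12\sum_aF(v_a,jv_a)$, so $\Lambda\kappa_c=z_c$. Thus $z_c$ is a sum of commutators in $H_c$, and
$$\langle c,N\rangle=0\quad\text{for every finite-dimensional }H_c\text{-module }N.\tag{1}$$

### 3.2. Quotients

Let $K=\operatorname{Aut}_G(R)$, with unitary subgroup $K^{\rm un}$. The algebra $TV\rtimes G$ is Morita equivalent to a path algebra, so King's theory [Ki] applies. Stability depends only on the signs of finitely many numbers $\langle\theta,N\rangle$. Hence each real $\theta$ is a convex combination of rational parameters with the same stable and semistable modules.

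The quotient $\mathcal M_{\theta,c}=\mathcal R_c^{\theta\text{-ss}}/\!/K$ parametrizes polystable modules. It is projective over $\mathcal M_{0,c}$, by a map that is an isomorphism over the locus of simple modules. Let $\overline{\mathcal R}$ be the reduced closure of the stable locus in $\mathcal R_c^{\theta\text{-ss}}$. Its quotient is $q:\overline{\mathcal R}\to Y_{\theta,c}$. Define the *tautological sheaves*
$$\mathcal A=(q_*\mathcal O_{\overline{\mathcal R}}\otimes\operatorname{End}R)^K,\qquad\mathcal P=\mathcal Ae.$$
We identify them with the sheaves of Theorem A in Section 6. There is a natural homomorphism $H_c\to\Gamma(\mathcal A)$. Over the stable locus $Y^s_{\theta,c}$, the map $q$ is a principal $K/\mathbb C^*$-bundle, and $\mathcal P$ is the universal module normalized by $e\mathcal P=\mathcal O$.

Put $\mu(B)=\sum_a[B(v_a)^*,B(v_a)]$ and
$$\mathcal N(\theta,c)=\{B\in\mathcal R_c:\mu(B)=z_\theta\}.$$
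By the Kempf–Ness theorem [Ki, §6], this set consists of polystable modules, and
$$\mathcal N(\theta,c)/K^{\rm un}\longrightarrow\mathcal M_{\theta,c}\tag{2}$$
is bijective. This includes real $\theta$: its Kempf–Ness function is a convex combination of those of equivalent rational parameters, so on a polystable orbit it is convex and proper modulo the stabilizer.

The map (2) is a homeomorphism because both sides are proper over $C^1/\!/K$. For the left side, an unbounded sequence with bounded invariants would rescale to give a nonzero point of the null cone with $\mu=0$, which is impossible.

Let $B\in\mathcal N(\theta,c)$, and let $P$ be the orthogonal projection onto a submodule $N$. Then
$$\langle\theta,N\rangle=\operatorname{tr}(P\mu(B))=-\sum_a\|PB(v_a)(1-P)\|^2 .$$
So $N^\perp$ is a submodule whenever $\langle\theta,N\rangle=0$. Apply this to the kernels and images of idempotents, which span the semisimple algebra $\operatorname{End}(R_B)$. It follows that this algebra is closed under adjoints. In particular, $B$ is stable exactly when its stabilizer in $K^{\rm un}$ consists of scalars.

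**Lemma 3.2.** *We have $(Y_{0,c},\mathcal A)=(X_c,H_c)$ and $Y^s_{0,c}=X_c^{\rm reg}$.*

*Proof.* For $\theta=0$, stable means simple. By (F2), the action on the line $eR$ defines an injection $Z_c\to\mathbb C[\overline{\mathcal R}]^K$. The target is generated by traces of elements of $H_c$ [LP]. On the simple locus these agree with the reduced traces, which lie in $Z_c$ by normality. So the injection is onto, and the stable locus is $X_c^{\rm reg}$.

It follows that $\overline{\mathcal R}$ is irreducible and $\mathcal A$ is torsion-free. By Burnside's theorem, $H_c\to\mathcal A$ is an isomorphism over $X_c^{\rm reg}$. Since $H_c$ is reflexive, it is an isomorphism everywhere. ∎

Let $W(\theta,c)$ be the finite set of isomorphism classes of $G$-submodules $N\subset R$ with $\langle\theta,N\rangle=\langle c,N\rangle=0$. By (1):
$$\text{if $\theta$ vanishes on $W(0,c)$, then $\theta$ and $0$ define the same (semi)stability on }\mathcal R_c.\tag{3}$$

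## 4. Rotation

Define an antilinear operator $J$ on $C^1$ by $(JB)(x)=B(jx)^*$. It commutes with $K^{\rm un}$, and $J^2=-1$.

**Proposition 4.1.** *If $B\in\mathcal N(\theta,c)$, then $(JB)^2=-\kappa_{c^\dagger}$ and $[B,JB]=\kappa_\theta$.*

*Proof.* The first identity is the adjoint of $B^2=\kappa_c$. Put $F=[B,JB]$, so that
$$F(x,y)=[B(x),B(jy)^*]+[B(jx)^*,B(y)].$$
This gives $\Lambda F=\mu(B)$ and $F(jx,jy)=F(x,y)^*$. Hence $D=F-\kappa_\theta$ satisfies
$$\Lambda D=0,\qquad D(jx,jy)=D(x,y)^*.$$

We claim that $\operatorname{tr}(D^2)=0$. The fourth power of an odd element is a supercommutator, so for all $u\in\mathbb C$,
$$0=\operatorname{tr}\big((B+uJB)^4\big)=\operatorname{tr}\big((\kappa_c+uF-u^2\kappa_{c^\dagger})^2\big).$$
The coefficient of $u^2$ gives $\operatorname{tr}(F^2)=2\operatorname{tr}(\kappa_c\kappa_{c^\dagger})=0$. Lemma 3.1 also gives $\operatorname{tr}(\kappa_\theta F)=\operatorname{tr}[\kappa_\theta B,JB]=0$ and $\operatorname{tr}(\kappa_\theta^2)=0$. This proves the claim.

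Expanding the wedge product, and using both orthonormal bases $(v_b)$ and $(jv_b)$, we find
$$\sum_{a,b}\operatorname{tr}(D^2)(v_a,jv_a,v_b,jv_b)=8\operatorname{tr}\big((\Lambda D)^2\big)-4\sum_{a,b}\operatorname{tr}\big(D(v_a,v_b)D(jv_a,jv_b)\big).$$
The left side is zero and the right side is $-4\sum\|D(v_a,v_b)\|^2$. So $D=0$. ∎

Put $B_u=B+uJB$, so that $JB_u=JB-\bar uB$. Computing $B_u^2$ and $\Lambda[B_u,JB_u]$ shows that $B_u\in\mathcal N(\theta_u,c_u)$, where
$$c_u=c+u\theta-u^2c^\dagger,\qquad\theta_u=(1-|u|^2)\theta-2\bar uc-2uc^\dagger .$$
The map $1+uJ$ is a $K^{\rm un}$-equivariant homeomorphism between these level sets, with inverse $(1-uJ)/(1+|u|^2)$. By (2) it induces a homeomorphism $\mathcal M_{\theta,c}\to\mathcal M_{\theta_u,c_u}$. This preserves the stable loci and hence their closures. On the stable loci it preserves $\mathcal P$ as a topological bundle with $G$-action.

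Call $u$ *good* if $W(0,c_u)=W(\theta,c)$. Since
$$\langle c_u,N\rangle=\langle c,N\rangle+u\langle\theta,N\rangle-u^2\overline{\langle c,N\rangle},$$
all but finitely many $u$ are good. For good $u$, the parameter $\theta_u$ vanishes on $W(0,c_u)$. By (3) and Lemma 3.2, each $B_u$ is then semisimple, and we obtain a homeomorphism
$$h:Y_{\theta,c}\longrightarrow X_{c_u},\qquad h(Y^s_{\theta,c})=X_{c_u}^{\rm reg}.\tag{4}$$

**Corollary 4.2.** *If $W(\theta,c)=W(\theta',c')$, there is a homeomorphism $Y_{\theta,c}\to Y_{\theta',c'}$ preserving the stable loci and, on them, the topological bundle $\mathcal P$ with its $G$-action.*

*Proof.* Write $\theta=\zeta_1$ and $2c=\zeta_2+i\zeta_3$ with $\zeta_k\in\mathfrak c_{\mathbb R}$. Multiplying $B$ by a unit complex number rotates $(\zeta_2,\zeta_3)$. For real $u$, the map $(1+uJ)/\sqrt{1+u^2}$ rotates $(\zeta_1,\zeta_2)$. These rotations generate $\mathrm{SO}(3)$.

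Let $W=W(\theta,c)$. After general rotations, every entry $\eta$ of each of the two triples satisfies $W(\eta,0)=W$. By (3), we may replace the first entry by any other such $\eta$ without changing the moduli space. Cyclic permutations lie in $\mathrm{SO}(3)$, so we can replace all three entries, one at a time. ∎

In particular, every $X_c$ is homeomorphic to some $Y_{\theta,0}$.

For $B,B'\in\mathcal N(\theta,c)$, define operators on $C^k$ by
$$d\phi=B\phi-(-1)^k\phi B',\qquad\delta\phi=(JB)\phi-(-1)^k\phi\,(JB').$$
By Proposition 4.1 and Lemma 3.1, $(d+u\delta)^2=[\kappa_{c_u},-]=0$ for all $u$. Thus $d^2=\delta^2=[d,\delta]=0$.

**Lemma 4.3.** *We have $[\Lambda,\delta]=d^*$ and $[\Lambda,d]=-\delta^*$. The dimension of $H^k(C,d+u\delta)$ is independent of $u$.*

*Proof.* Let $\xi_a$ denote exterior multiplication by the $a$-th dual basis vector, and put $\tau(x)A=B(x)A-AB'(x)$. Then
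$$d=\sum_a\xi_a\otimes\tau(v_a),\qquad\delta=\sum_a\xi_a\otimes\tau(jv_a)^*.$$
We have $\xi_a^*=\iota(v_a)$ and $[\Lambda,\xi_a]=\iota(jv_a)$. The two identities follow by computing $d^*$ and $\delta^*$ in the basis $(jv_a)$. All these operators commute with $G$, so the identities restrict to $C$.

Applying $[\Lambda,-]$ to $d^2=\delta^2=[d,\delta]=0$ gives
$$[d,\delta^*]=[\delta,d^*]=0,\qquad[d,d^*]=[\delta,\delta^*].$$
The Laplacian of $d+u\delta$ is therefore $(1+|u|^2)[d,d^*]$. Its kernel, which computes the cohomology, does not depend on $u$. ∎

**Proposition 4.4.** *Let $u$ be good and $y\in Y_{\theta,c}$. Then $(Y_{\theta,c},y)$ and $(X_{c_u},h(y))$ have a common étale neighbourhood on which $\mathcal A$ and $H_{c_u}$ become isomorphic, compatibly with the maps from $\mathbb CG$.*

*Proof.* Represent $y$ by $B\in\mathcal N(\theta,c)$ and take $B'=B$, so that $d$ and $\delta$ are odd derivations. We show that $B$ and $B_u$ have the same Luna slice. Put
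$$\Sigma=C^1\cap\ker d^*=C^1\cap\ker(\Lambda\delta).$$

On $C^0$ we have $d^*(d+u\delta)=d^*d$. Also $\ker d\subset\ker\delta$ there, because $\operatorname{End}(R_B)$ is closed under adjoints. Hence $B$ and $B_u$ have the same stabilizer $K_B$. Moreover $\Sigma$ is a $K_B$-stable complement to both orbit tangent spaces, $dC^0$ and $(d+u\delta)C^0$.

Next, $d$ is injective on $\delta\Sigma$. Indeed, let $D=\delta\alpha$ with $\alpha\in\Sigma$ and $dD=0$. Then $\Lambda D=0$, so $\delta^*D=-[\Lambda,d]D=0$, and $\|D\|^2=(\alpha,\delta^*D)=0$. Therefore
$$\Sigma^\circ=\{\alpha\in\Sigma:\ d+[\alpha,-]\text{ is injective on }\delta\Sigma\}$$
is a $K_B$-stable Zariski neighbourhood of $0$.

Let $\alpha\in\Sigma^\circ$ and $w\in\mathbb C$. The condition $B_w+\alpha\in\mathcal R_{c_w}$ reads
$$d\alpha+w\,\delta\alpha+\alpha^2=0.$$
Applying $\delta$ gives $(d+[\alpha,-])\delta\alpha=0$, and so $\delta\alpha=0$. The condition is thus equivalent to
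$$\delta\alpha=0,\qquad d\alpha+\alpha^2=0,$$
which does not involve $w$.

Consider the two maps $K\times^{K_B}\Sigma^\circ\to C^1$ sending $[k,\alpha]$ to $k(B+\alpha)$ and to $k(B_u+\alpha)$. They are étale at $[1,0]$. They identify its orbit with a closed orbit in $(C^1)^{\theta\text{-ss}}$ and in $C^1$, respectively. By Luna's fundamental lemma [Lu], on a common saturated affine neighbourhood both maps are base changes of étale maps between quotients.

We have shown that the preimages of $\mathcal R_c$ and $\mathcal R_{c_u}$ coincide. The preimages of the stable and simple loci also coincide, since each consists of the points with closed orbit and scalar stabilizer. The same then holds for the reduced closures. Now take quotients, and use that covariants commute with flat base change. ∎

By (4), $Y_{\theta,c}$ is connected. By Proposition 4.4, it is therefore an irreducible normal Gorenstein variety with rational singularities, and its smooth locus is $Y^s_{\theta,c}$. The sheaves $\mathcal P$ and $\mathcal A=\mathcal End\,\mathcal P$ are MCM.

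The simple locus is a nonempty open subset, so we get a projective birational morphism $\pi:Y_{\theta,c}\to X_c$. The map $H_c\to\Gamma(\mathcal A)$ is $Z_c$-linear, as one checks on that locus.

## 5. The derived equivalence

In this section write $Y=Y_{\theta,c}$, $X=X_c$, $H=H_c$ and $Z=Z_c$. We need two preliminary observations.

**Simple modules.** Let $B\in\mathcal N(\theta,c)$ represent $y\in Y$. Its orbit is closed, so evaluation maps $\mathcal A/\mathfrak m_y\mathcal A$ onto the semisimple algebra $\operatorname{End}_{K_B}(R)$. If a local section of $\mathcal A$ vanishes at $B$, the nonleading coefficients of its characteristic polynomial lie in $\mathfrak m_y$. By Cayley–Hamilton, the kernel of evaluation is a nil ideal. Hence:
$$\text{the simple $\mathcal A$-modules at $y$ are the simple summands of }R_B.\tag{5}$$

**The Koszul resolution.** Put $P_k=(H\otimes\bigwedge^kV\otimes H)_G$, the coinvariants for $g(a\otimes w\otimes b)=ag^{-1}\otimes gw\otimes gb$. Define
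$$\partial(a\otimes x_1\wedge\dots\wedge x_k\otimes b)=\sum_i(-1)^{i-1}(ax_i\otimes w_i\otimes b-a\otimes w_i\otimes x_ib),$$
where $w_i$ omits $x_i$. Then $\partial^2(a\otimes w\otimes b)$ is a combination of terms $as\otimes w'\otimes b-a\otimes w'\otimes sb$, with $w'$ the contraction of $w$ with $\omega_s$. These vanish because $s$ fixes $w'$.

The associated graded complex is the Koszul resolution of $SV\rtimes G$. So $P_\bullet$ is a projective bimodule resolution of $H$ of length $2n$. In particular, $H$ has finite global dimension, and $(C,d)$ computes $\operatorname{Ext}_H^*(R_{B'},R_B)$.

Suppose that $B$ and $B'$ represent different points of $Y$. By (4), for good $u$ the modules $R_{B_u}$ and $R_{B'_u}$ have different central characters. So $(C,d+u\delta)$ is acyclic, and Lemma 4.3 gives
$$\operatorname{Ext}_H^*(R_{B'},R_B)=0.\tag{6}$$

**Theorem 5.1.** *The functors $\Phi=\mathbf R\Gamma$ and $\Psi=\mathcal A\otimes^{\mathbf L}_H-$ are inverse equivalences between $D^b(\operatorname{coh}\mathcal A)$ and $D^b(\operatorname{mod}H)$. The morphism $\pi$ is crepant.*

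*Proof.* **Step 1.** Let $U_1,U_2\subset Y$ be nonempty affine open sets, and put $A_i=\mathcal A(U_i)$. We show that multiplication is an isomorphism
$$A_1\otimes_H^{\mathbf L}A_2\xrightarrow{\ \sim\ }\mathcal A(U_1\cap U_2).\tag{7}$$

The left side is the complex $Q=A_1\otimes_HP_\bullet\otimes_HA_2$, of length $2n$. Its terms are projective over $A_1\otimes A_2^{\rm op}$ and MCM on $U_1\times U_2$.

Suppose $Q$ is not exact at a closed point $(y,y')$, represented by $(B,B')$. Its lowest nonzero homology there has a simple quotient. By (5), that quotient is a summand of $\operatorname{Hom}_{\mathbb C}(R_{B'},R_B)$. So
$$\operatorname{Hom}_{A_1\otimes A_2^{\rm op}}\big(Q,\operatorname{Hom}_{\mathbb C}(R_{B'},R_B)\big)=(C,d)$$
is not acyclic, and (6) forces $y=y'$. Thus the homology of $Q$ is supported on the diagonal, which has codimension $2n$.

The acyclicity lemma [PS] concerns a bounded complex of finite modules over a local ring. If $\operatorname{depth}Q_k\ge k$ for all $k$ and the higher homology has finite length, then the higher homology vanishes. Applying it at a minimal prime of the support of $\bigoplus_{k>0}H_k(Q)$ shows that this support is empty.

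The depth lemma now gives $\operatorname{depth}H_0(Q)_{\mathfrak p}\ge\operatorname{ht}\mathfrak p-2n$. So the only associated point of $H_0(Q)$ is the generic point of the diagonal. The map $H_0(Q)\to\mathcal A(U_1\cap U_2)$ is surjective because $Y$ is separated. It is an isomorphism at that generic point, because $(Y,\mathcal A)=(X,H)$ over $X^{\rm reg}$. This proves (7).

**Step 2.** For a coherent $\mathcal A$-module $\mathcal F$, (7) gives $A_1\otimes^{\mathbf L}_H\mathcal F(U_2)=\mathcal F(U_1\cap U_2)$. Apply this to the terms of the Čech complex of a finite affine cover. It follows that the counit $\Psi\Phi\mathcal F\to\mathcal F$ is an isomorphism on each $U_1$. So $\Phi$ is fully faithful.

**Step 3.** Since $H$ is MCM over the Gorenstein ring $Z$ and Azumaya in codimension one, the trace form identifies $\mathbf R\mathrm{Hom}_Z(H,Z)$ with $H$. Likewise $\mathbf R\mathcal Hom_Y(\mathcal A,\mathcal O_Y)=\mathcal A$.

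Both $X$ and $Y$ have rational singularities, so $\mathbf R\Gamma(\mathcal O_Y)=Z$. By adjunction, the trace $\mathcal A\to\mathcal O_Y$ gives a morphism of complexes of $H$-modules
$$\Phi\mathcal A\to\mathbf R\mathrm{Hom}_Z(H,Z)=H.$$
Its composite with the unit $H\to\Phi\mathcal A$ is generically the identity, hence is the identity. So $\Phi\mathcal A=H\oplus N$, where $N$ has $Z$-torsion cohomology.

The projector onto $N$ is a torsion element of $\operatorname{End}(\Phi\mathcal A)$. By Step 2 this ring is $\Gamma(\mathcal A)^{\rm op}$, which is torsion-free. Hence $N=0$. Since $H$ generates $D^b(\operatorname{mod}H)$, the unit is always an isomorphism, and $\Phi$ is an equivalence.

**Step 4.** Write $K_Y=\pi^*K_X+\Delta$. The divisor $\Delta$ is exceptional and Cartier, and it is effective by (F3). Grothendieck duality gives
$$\Phi(\mathcal A(\Delta))\cong\mathbf R\mathrm{Hom}_Z(\Phi\mathcal A,Z)\cong H.$$
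So $\Phi\mathcal A\to\Phi(\mathcal A(\Delta))$ is a map of reflexive modules that is an isomorphism over $X^{\rm reg}$. It is therefore an isomorphism. Since $\Phi$ is an equivalence, $\mathcal A=\mathcal A(\Delta)$, and $\Delta=0$. ∎

**Corollary 5.2.** *If $Y_{\theta,c}$ is smooth, then every $\theta$-semistable module is stable, and $Y_{\theta,c}$ is the fine moduli scheme. Moreover $\mathbf R\Gamma(\mathcal P\otimes-):D^b(\operatorname{coh}Y_{\theta,c})\to D^b(\operatorname{mod}H_c)$ is an equivalence.*

*Proof.* The MCM sheaf $\mathcal P$ is locally free, so the equivalence follows from Morita theory.

By Proposition 4.4, $X_{c_u}$ is smooth for good $u$. By (F2), every point of $\mathcal R_{c_u}$ is then simple. Rotating back, every point of $\mathcal M_{\theta,c}$ is stable. So $Y$ is the reduction of King's fine moduli scheme. The tangent space of that scheme at $y$ is
$$\operatorname{Ext}^1_H(\mathcal P|_y,\mathcal P|_y)=\operatorname{Ext}^1_Y(\mathcal O_y,\mathcal O_y),$$
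which has dimension $2n$. The scheme is therefore smooth, and equals $Y$. ∎

## 6. Every crepant model is a moduli space

Let $\mathbf 1\in\mathfrak c_{\mathbb R}$ be the constant function.

**Lemma 6.1.** *There is a closed subset $X'\subset X_c$ of codimension at least three with the following property. If $L$ is a simple $H_c$-module with $eL=0$ and central character outside $X'$, then $\langle\mathbf 1,L\rangle<0$.*

*Proof.* By (F2), $H_c/H_ceH_c$ has support of dimension at most $2n-2$. Each $L$ with $eL=0$ is a module over the quotient $N$ of this algebra by one of its finitely many minimal primes. Let $X'$ be the union of the supports of those $N$ of dimension less than $2n-2$, and of the images of the non-Azumaya loci of the others.

Fix $N$ of dimension $2n-2$. Its Azumaya locus is connected, so the simple modules $L$ over that locus all have the same $G$-character. The generic fibre of $N$ has a positive multiple of this character. Thus, as $\rho$ ranges over $\operatorname{Irr}G$, the numbers $\dim\operatorname{Hom}_G(\rho,L)$ are proportional to the multiplicities in dimension $2n-2$ of the filtered $Z_c$-modules $\operatorname{Hom}_G(\rho,N)$. Here multiplicity means the leading coefficient of the Hilbert function, so it can be computed from $\operatorname{gr}N$.

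Now $\operatorname{gr}N$ is an equivariant coherent sheaf on $V^*\cong V$ with no nonzero invariant sections. It is therefore supported on the non-free locus, and its components of dimension $2n-2$ are subspaces $V^s$ with $s\in\mathcal S$.

Let $\Gamma$ be the pointwise stabilizer of such a subspace, so that $\Gamma\setminus\{1\}\subset\mathcal S$. Filtering the generic stalk along $V^s$ by powers of the maximal ideal gives a representation $\sigma$ of $\Gamma$. By Frobenius reciprocity and Galois descent, the orbit of $V^s$ contributes $m\dim\operatorname{Hom}_\Gamma(\rho,\sigma)$ to the multiplicity, with $m>0$ independent of $\rho$. Taking $\rho$ trivial gives $\sigma^\Gamma=0$.

So the character of $L$ is a positive combination of characters $\operatorname{Ind}_\Gamma^G\sigma$ with $\sigma\neq0$ and $\sigma^\Gamma=0$. For each of these,
$$\langle\mathbf 1,\operatorname{Ind}_\Gamma^G\sigma\rangle=[G:\Gamma]\sum_{s\in\Gamma\setminus\{1\}}\operatorname{tr}(s,\sigma)=-[G:\Gamma]\dim\sigma<0.\qquad∎$$

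Call $\theta\in\mathfrak c_{\mathbb Q}$ *generic* if every element of $\mathfrak c$ vanishes on $W(\theta,0)$. This excludes finitely many hyperplanes.

On the stable locus put $\mathcal P_\rho=\operatorname{Hom}_G(\rho,\mathcal P)$. For $\eta\in\mathfrak c_{\mathbb Q}$ define
$$\mathcal L(\eta)=-\sum_{\rho\in\operatorname{Irr}G}\langle\eta,\rho\rangle\,[\det\mathcal P_\rho]\in\operatorname{Pic}(Y^s_{\theta,c})_{\mathbb Q}.$$
By the GIT construction, $\mathcal L(\theta)$ is the restriction of an ample class on $Y_{\theta,c}$.

**Lemma 6.2.** *If $\theta$ is generic, then $\mathcal L:\mathfrak c_{\mathbb Q}\to\operatorname{Pic}(Y^s_{\theta,c})_{\mathbb Q}$ is surjective, and $Y_{\theta,c}$ is $\mathbb Q$-factorial and terminal.*

*Proof.* Write $Y^s=Y^s_{\theta,c}$. We claim that $H^1(Y^s,\mathbb Q)=0$ and that the classes $c_1\mathcal L(\eta)$ span $H^2(Y^s,\mathbb Q)$. Since $W(\theta,c)=W(\theta,0)$, Corollary 4.2 reduces the claim to the case $c=0$.

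In that case $Y^s$ contains $V^{\rm free}/G$ as a dense open set. This set has no rational cohomology in degrees one and two, because $V\setminus V^{\rm free}$ has complex codimension at least two. Hence $H^1(Y^s,\mathbb Q)=0$, and $H^2(Y^s,\mathbb Q)$ is spanned by divisor classes.

By Theorem 5.1, every line bundle on $Y^s$ has the form $e\Psi(N)|_{Y^s}$. The group $K_0(H_0)$ is generated by the modules $H_0\otimes_{\mathbb CG}\rho$, which this functor sends to $\mathcal P_\rho^\vee$. So $\chi_\rho\mapsto c_1(\mathcal P_\rho)$ defines a surjection $\gamma$ from class functions on $G$ to $H^2(Y^s,\mathbb C)$. It kills constants, since $e\mathcal P=\mathcal O$.

Let $g\notin\mathcal S\cup\{1\}$, and let $\lambda$ be a character of $\langle g\rangle$. The module $\operatorname{Ind}_{\langle g\rangle}^G(\mathcal O_{V^g}\otimes\lambda)$ has support of codimension at least four. By (F4), its image under $\Psi$ has support of codimension at least two, so its first Chern class on $Y^s$ vanishes. The Koszul resolution of $\mathcal O_{V^g}$ then shows that $\gamma$ kills the class function induced from
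$$k\longmapsto\lambda(k)\det\big(1-k\mid(V/V^g)^*\big),\qquad k\in\langle g\rangle.$$
The determinant is nonzero at $k=g$. Taking linear combinations over $\lambda$, we see that $\gamma$ kills the indicator function of the class of $g$.

Thus $\gamma$ is already surjective on class functions supported on $\mathcal S$. These are exactly the functions $\sum_\rho\langle\eta,\rho\rangle\chi_\rho$ with $\eta\in\mathfrak c$. This proves the claim.

Now let $c$ be arbitrary. The map $c_1:\operatorname{Pic}(Y^s)_{\mathbb Q}\to H^2(Y^s,\mathbb Q)$ is injective. Indeed, a smooth projective compactification has $b_1=0$, and the kernel of restriction on $H^2$ is spanned by boundary divisors. So $\mathcal L$ is surjective.

All $\eta$ near $\theta$ define the same stability. The corresponding classes $\mathcal L(\eta)$ are therefore $\mathbb Q$-Cartier on $Y_{\theta,c}$, and they span its rational class group. Hence $Y_{\theta,c}$ is $\mathbb Q$-factorial.

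Finally, let $u$ be good. By (5), applied to $Y_{0,c_u}$, and by (1), every simple $H_{c_u}$-module $L$ has its class in $W(0,c_u)=W(\theta,c)$. So $\langle\mathbf 1,L\rangle=0$. By Lemma 6.1 and (F2), $X_{c_u}$ is smooth in codimension two, and by (F4) it is terminal. Proposition 4.4 transfers this to $Y_{\theta,c}$. ∎

### Proof of Theorem A

Choose a generic $\theta_0$ so close to $\mathbf 1$ that Lemma 6.1 holds with $\theta_0$ in place of $\mathbf 1$. This is possible because simple modules have only finitely many $G$-characters. Put $T=Y_{\theta_0,c}$. Call an open subset of $T^s$ *big* if its complement in $T$ has codimension at least two.

**Step 1: the modules over $X_c\setminus X'$.** Let $N$ be a polystable module representing a point of $T$ over $X_c\setminus X'$. The quotient $N/H_ceN$ is killed by $e$. If it were nonzero, $\theta_0$ would be negative on it, contradicting semistability. So $N$ is generated by the line $eN$. Every proper submodule is then killed by $e$, so $N$ is stable.

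Thus $T$ is smooth over $X_c\setminus X'$, and $H_ce$ generates $\mathcal P$ there. By (F4), this open subset of $T$ is big. Also by (F4), the centre on $T$ of any divisor of discrepancy zero over $X_c$ meets this smooth open set. Such a divisor must therefore be a divisor on $T$.

Let $Y$ be any crepant model, and let $f:T^\circ\to Y$ be the birational map, restricted to a big open set on which it is defined. We have just shown that $f^{-1}$ is a local isomorphism at every codimension-one point of $Y$. By normality,
$$\Gamma(T^\circ,f^*\mathcal E)=\Gamma(Y,\mathcal E)\quad\text{for every line bundle $\mathcal E$ on }Y.\tag{8}$$

**Step 2: admissible parameters.** Call $\eta\in\mathfrak c_{\mathbb Q}$ *admissible* if the fibres of $\mathcal P$ over some big open set $T^\circ$ are $\eta$-semistable. In that case there is a classifying morphism $f_\eta:T^\circ\to Y_{\eta,c}$, which pulls the ample GIT class back to $\mathcal L(\eta)$.

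The fibres over $X_c^{\rm reg}$ are simple, so only the finitely many exceptional prime divisors $E_i\subset T$ impose conditions. Having a submodule of a given $G$-type is a closed condition. Hence admissibility is a finite set of rational inequalities $\langle\eta,N\rangle\le0$, where $N$ runs over the types of proper nonzero submodules at general points of the $E_i$. All these inequalities are strict at $\theta_0$.

**Step 3: identifying $Y$.** Fix an ample line bundle $\mathcal E$ on the given crepant model $Y$. By Lemma 6.2, $[f^*\mathcal E]=\mathcal L(\theta)$ for some $\theta\in\mathfrak c_{\mathbb Q}$. We claim that $\theta$ is admissible.

If not, there is a rational $r\in(0,1)$ such that $\eta=(1-r)\theta_0+r\theta$ is admissible and one of the inequalities is an equality. Then $f_\eta$ sends some $E_i$ into the strictly semistable locus of $Y_{\eta,c}$. This is the singular locus of a normal variety, so $f_\eta$ contracts $E_i$. By Theorem 5.1 and (8), all sections of sufficiently divisible multiples of $\mathcal L(\eta)$ on $T^\circ$ come from $Y_{\eta,c}$. They therefore cannot embed $T^\circ$.

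On the other hand,
$$\mathcal L(\eta)=(1-r)\mathcal L(\theta_0)+r[f^*\mathcal E]$$
is the sum of an ample class and a semiample class. So the sections of a multiple do embed $T^\circ$. This contradiction proves the claim.

Applying (8) to $f$ and to $f_\theta$, for sufficiently divisible $m$ we obtain isomorphisms over $X_c$:
$$Y\cong\operatorname{Proj}\bigoplus_{k\ge0}\Gamma(T^\circ,f^*\mathcal E^{mk})\cong Y_{\theta,c}.$$

**Step 4: identifying $\mathcal P$.** At each codimension-one point of $Y_{\theta,c}$, the tautological sheaf agrees with that of $T$. By Step 1 it is generated there by $H_ce$. Thus the $H_c$-linear map
$$\pi^*(H_ce)/\text{torsion}\longrightarrow\mathcal P$$
is an isomorphism in codimension one. Since $\mathcal P$ is reflexive, $\mathcal P=(\pi^*(H_ce))^{\vee\vee}$.

So the tautological sheaves are the sheaves in Theorem A. Parts 1 and 2 follow from Proposition 4.4 and Theorem 5.1. Part 3 follows from Step 3, Theorem 5.1 and Lemma 6.2. Part 4 is Corollary 5.2. ∎

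## 7. Global quotients

**Lemma 7.1.** *Let $(U,o)\to(V/G,0)$ be a connected affine étale neighbourhood, and let $Y\to U$ be a crepant model. After shrinking $U$ around $o$, the model $Y$ is the base change of a crepant model of $V/G$.*

*Proof.* Take $T$ as in Section 6, with $c=0$. Scaling of $C^1$ gives a $\mathbb C^*$-action on $T$ preserving each exceptional divisor $E_i$.

Let $\widetilde E_i$ be the normalization of $E_i$. The ring $\Gamma(\widetilde E_i,\mathcal O)$ is a graded domain, finite over $\mathbb C[V]^G$. So it is nonnegatively graded, with $\mathbb C$ in degree zero, and its spectrum has a single point over $0$. By Stein factorization, the fibre of $\widetilde E_i$ over $0$ is connected.

Hence only one component of the normal scheme $\widetilde E_i\times_{V/G}U$ meets the fibre over $o$. Remove from $U$ the images of the other components. The exceptional prime divisors of $T_U=T\times_{V/G}U$ are now exactly the pullbacks of the $E_i$.

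The argument for (8) applies to $T_U\dashrightarrow Y$. Pull an ample divisor on $Y$ back to a big open subset of $T_U$. Since $U$ has quotient singularities, it is $\mathbb Q$-factorial. So after taking a multiple and shrinking $U$, this divisor is linearly equivalent to the pullback of some $\Delta=\sum a_iE_i$.

Put $S=\bigoplus_k\Gamma(T,\mathcal O(k\Delta))$. By (8) and flat base change, $S\otimes_{\mathbb C[V]^G}\mathcal O(U)$ is the section ring of an ample bundle on $Y$. Replacing $\Delta$ by a multiple, we may assume that this ring is generated in degree one. The cokernel of $S_1^{\otimes k}\to S_k$ then has closed conical support avoiding $0$, so it vanishes.

Thus $\operatorname{Proj}S\to V/G$ is projective, birational and $\mathbb C^*$-equivariant, with base change $Y$. It is normal and crepant over a neighbourhood of $0$, and hence everywhere by scaling. ∎

### Proof of Theorem B

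Put $X=M/\Gamma$, $\mathcal H=p_*\mathcal O_M\rtimes\Gamma$ and $\mathcal A=\mathcal End\,\mathcal P$. Then $\operatorname{coh}\mathcal H=\operatorname{coh}^\Gamma M$. The action is free in codimension one, so $\mathcal H=\mathcal End_X(p_*\mathcal O_M)$. The natural map $\pi^*\mathcal H\to\mathcal A$ defines the functor $\mathbf R\pi_*$ to $\mathcal H$-modules, with left adjoint $\mathcal A\otimes^{\mathbf L}_{\pi^{-1}\mathcal H}\pi^{-1}(-)$.

As in the proof of Theorem 5.1, these functors are inverse equivalences provided that:

1. $\mathcal H\to\mathbf R\pi_*\mathcal A$ is an isomorphism;
2. (7) holds over each affine open subset of $X$.

Both conditions concern maps that commute with flat base change on $X$. They can therefore be checked étale locally on $X$.

Let $m\in M$, $G=\Gamma_m$ and $V=T_mM$. By Luna's theorem, $(X,p(m))$ and $(V/G,0)$ have a common étale neighbourhood $U$ on which $p_*\mathcal O_M$ becomes a direct sum of $[\Gamma:G]$ copies of $H_0e$. By Lemma 7.1, we may assume that $Y\times_XU$ is pulled back from a crepant model of $V/G$.

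Reflexive hulls commute with étale base change. So over $U$, the sheaves $\mathcal H$ and $\mathcal A$ are matrix algebras over the pullbacks of the algebras in Theorem A. Both conditions now follow from Theorem A and (7).

The same local description shows that $\mathcal P$ is MCM. If $Y$ is smooth, $\mathcal P$ is therefore locally free, and Morita equivalence completes the proof. ∎
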